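\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Cone}{\mathcal{C}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\hdim}{hdim}
\DeclareMathOperator{\Gal}{Gal}

\newcommand{\proof}{\noindent{\em Proof: }}
\newcommand{\qed}{\hspace{\fill}$\square$}
\newcommand{\ra}{\rightarrow}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\title{Weakly Maximal Subgroups of the Nottingham Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

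\maketitle

\begin{abstract}
Let $k$ be a finite field of odd characteristic $p$, and let
$\N$ be the Nottingham group of wild automorphisms of
$K=k((t))$.  We classify the subgroups of $\N$ which are maximal
among the closed subgroups of infinite index.  For $p\ge5$ they
are the stabilizers of maximal subfields over which $K$ is
separable, of projective structures, and of certain tori in the
Lie algebra of derivations of $K$.  For $p=3$ there is one more
family.  The classification follows from an analogue for $\N$
of Pink's theorem on compact linear groups, which describes
every closed subgroup that stabilizes no $K^p$-line of
derivations.
\end{abstract}

\section{Introduction}

Let $k$ be a finite field of odd characteristic $p$, let
$K=k((t))$, and let $F=K^p$.  The Nottingham group $\N$ is the
pro-$p$ group of continuous $k$-automorphisms $g$ of $K$ such
that $g(t)\equiv t\pmod{t^2}$.  A closed subgroup of $\N$ is
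{\em weakly maximal} if it is maximal among the closed subgroups
of infinite index.  We will find all such subgroups.

Let $W$ be the Lie algebra of derivations of $K$.  It has
dimension 1 over $K$ and dimension $p$ over $F$, and $\N$ acts
on it by $g\cdot\xi=g\xi g^{-1}$.  We write $G(M)$ for the
stabilizer in $\N$ of a subset $M$ of $W$.  By a {\em line} we
mean a one-dimensional $F$-subspace of $W$.  For each nonzero
$\xi\in W$ there is $c(\xi)\in F$ such that $\xi^p=c(\xi)\xi$,
and for each $x\in K\smallsetminus F$ there is a unique
$\partial_x\in W$ such that $\partial_x(x)=1$.

Call a closed subfield $L$ of $K$ {\em separating} if $K/L$ is
finite and separable, and {\em primitive} if in addition
$L\ne K$ and no field lies strictly between $L$ and $K$.  For
$L$ separating, $x\in L\smallsetminus F$, and $q\ge5$ a power of
$p$, we define Lie subrings of $W$ by
\begin{align}
W(L)&=L\partial_x=\{\xi\in W:\xi(L)\subset L\}, \\
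S(L,q,x)&=(L^q+L^qx+L^qx^2)\partial_x, \\
B(x)&=(F+Fx)\partial_x.
\end{align}
The rings $W(L)$ and $S(L,q,x)$ will be called {\em standard}.
Set $(q_0,\nu)=(p,\frac{p-1}{2})$ if $p\ge5$, and
$(q_0,\nu)=(9,2)$ if $p=3$.  Let $\M$ be the set consisting of
\begin{enumerate}
\item the rings $W(L)$ with $L$ primitive;
\item the rings $S(K,q_0,x)$;
\item the lines $F\xi$ such that $c(\xi)$ is not a $\nu$th power
in $F$;
\item if $p=3$, the rings $B(x)$.
\end{enumerate}

\begin{theorem} \label{main}
The map $M\mapsto G(M)$ is a bijection from $\M$ onto the set of
weakly maximal subgroups of $\N$.  A closed subgroup of $\N$ is
open if and only if it stabilizes no member of $\M$.
\end{theorem}

The groups of types 1, 2, 4 are defined by the conditions
$g(L)=L$, $g(x)\in\mathrm{PGL}_2(K^{q_0})\cdot x$, and
$g(x)\in F+Fx$ respectively.  An example of type 3 is given by
$\xi=(1+t^{2p-1})\partial_t$, for which the well-known formula
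$c(f\partial_t)=-\partial_t^{p-1}(f^{p-1})$ gives $c(\xi)=-t^p$.
We deduce Theorem~\ref{main} from a structure theorem for closed
subgroups:

\begin{theorem} \label{structure}
A closed subgroup $H$ of $\N$ stabilizes no line if and only if
$H$ is an open subgroup of $G(M)$ for some standard Lie ring
$M$.  In this case $M$ is uniquely determined by $H$.
\end{theorem}

Camina \cite{Cam} proved that every countably based pro-$p$
group embeds in $\N$, so one cannot hope to list all the closed
subgroups.  Work on the large subgroups has followed two paths.
Barnea, Shalev and Zelmanov \cite{BSZ} studied maximal graded
subalgebras of loop algebras, and Barnea and Shalev \cite{BS}
used graded subalgebras to restrict the Hausdorff dimensions of
subgroups of $\N$.  Explicit families of subgroups were
constructed by Fesenko \cite{Fes}, by Barnea and Klopsch
\cite{BK}, and by Ershov \cite{Ersh}, whose groups
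$\mathcal{Q}^1(s,r)$ correspond to the rings $S(K,p^s,t^r)$.
Generation of open subgroups was studied recently in
\cite{BLPV}.  As far as we know, the weakly maximal subgroups
had not been classified for any $p$.  The associated graded Lie
ring is too coarse for this purpose: if $K/L$ is wildly ramified
then the graded Lie ring of $G(W(L))$ is abelian in large
degrees, although this group is commensurable with the
Nottingham group of $L$.

Theorem~\ref{structure} is modeled on Pink's theorem
\cite{Pink}, which says roughly that a compact Zariski dense
subgroup of a simple group over a local field is open in a form
of the group over a closed subfield.  In place of a Zariski
closure we attach to $H$ a closed Lie subring of $W$, obtained
by compactness from rescaled deep elements of $H$.  The subfield
is then recovered from Wronskians.  Our methods do not cover
$p=2$, where the line $F\partial_t$ is stable under all of $\N$.

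The theorems have the following consequence.  It contrasts with
the situation for regular branch groups, where there are
uncountably many classes of weakly maximal subgroups \cite{BLN}.

\begin{cor} \label{count}
(a) The weakly maximal subgroups of $\N$ fall into a countably
infinite set of conjugacy classes.  Those of types 1, 2, 3, 4
have Hausdorff dimension $1/[K:L]$, $3/q_0$, $1/p$, $2/3$
respectively. \smallskip \\
(b) The closed subgroups which stabilize no line fall into
countably many conjugacy classes.  They include all closed
subgroups of Hausdorff dimension greater than $2/p$.
\end{cor}

We let $v$ denote the valuation on $K^{sep}$ such that $v(t)=1$.
The depth of $g\in\N$ is $i(g)=v(g(t)-t)-1$, and $\N_n$ is the
subgroup of elements of depth at least $n$.  The Hausdorff
dimension of a closed subgroup $H$ is
$\hdim H=\liminf_n\log|H\N_n:\N_n|/\log|\N:\N_n|$.  We set
$[g,h]=ghg^{-1}h^{-1}$.  A {\em local subfield} of $K$ is a
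closed subfield $E$ with $[K:E]<\infty$.  The letter $C$ denotes
a constant which depends only on the fields, elements and Lie
rings that have been fixed; its value may change from one
formula to the next.

\section{Derivations and their stabilizers} \label{der}

This section compares automorphisms of large depth with
derivations, and describes the groups $G(M)$ near the identity.
The results apply equally to any other local field of
characteristic $p$ in place of $K$.

A local subfield $L$ is separating if and only if $LF=K$.  Since
$[K:F]=p$, this means that $L\not\subset F$.  Hence every local
subfield has the form $L^q$, with $L$ separating and $q\ge1$ a
power of $p$.

Set $\ord(f\partial_t)=v(f)-1$ and
$W_n=\{\xi\in W:\ord\xi\ge n\}$.  Then $\ord$ defines a norm on
$W$ over every local subfield.  We will often use the fact that
any two norms on a finite-dimensional vector space over a local
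field are equivalent.  For an additive map $A:K\ra K$ we write
$A=O(n)$ if $v(Az)\ge v(z)+n$ for all $z\in K$.  A derivation is
$O(n)$ if and only if it lies in $W_n$.  For $g\in\N$ define
\begin{equation}
\delta(g)=(g(t)-t)\partial_t,
\end{equation}
so that $\ord\delta(g)=i(g)$.

\begin{lemma} \label{calc}
Let $g\in\N_i$, $h\in\N_j$, $\gamma\in\N$, and $\eta\in W$.
Then \medskip \\
(a) $g=1+\delta(g)+O(2i)$. \smallskip \\
(b) $\delta(gh)\equiv\delta(g)+\delta(h)\pmod{W_{i+j}}$.
\smallskip \\
(c) $\delta([g,h])\equiv[\delta(g),\delta(h)]
\pmod{W_{i+j+\min\{i,j\}}}$. \smallskip \\
(d) $\delta(\gamma g\gamma^{-1})\equiv\gamma\cdot\delta(g)
\pmod{W_{2i}}$. \smallskip \\
(e) $g\cdot\eta\equiv\eta+[\delta(g),\eta]
\pmod{W_{2i+\ord\eta}}$.
\end{lemma}

\proof Write $g(t)=t(1+\epsilon)$, so that $v(\epsilon)\ge i$.
For $a\in\Z$ we have
$(g-1-\delta(g))t^a=t^a((1+\epsilon)^a-1-a\epsilon)$, which
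gives (a).  Conversely, if an element of $\N$ has the form
$1+\xi+O(n)$ with $\xi\in W$, then by evaluating at $t$ we see
that its image under $\delta$ is congruent to $\xi$ modulo
$W_n$.  Thus (d) follows by conjugating (a), while (b), (c), (e)
follow from (a) and the identities
\begin{align*}
gh-1&=(g-1)+(h-1)+(g-1)(h-1), \\
[g,h]-1&=\bigl((g-1)(h-1)-(h-1)(g-1)\bigr)g^{-1}h^{-1}, \\
g\cdot\eta-\eta&=\bigl((g-1)\eta-\eta(g-1)\bigr)g^{-1}.
\end{align*}
\qed

\begin{lemma} \label{hensel}
Let $x\in K\smallsetminus F$.  For every $\epsilon\in K$ of
sufficiently large valuation there is $g\in\N$ such that
$g(x)=x+\epsilon$ and
$\delta(g)\equiv\epsilon\partial_x\pmod{W_{2v(\epsilon)-C}}$.
\end{lemma}

\proof Write $x=\phi(t)$ with $\phi\in k((X))$.  For $v(s)\ge2$
the function $s\mapsto\phi(t+s)-\phi(t)$ is given by a
convergent power series in $s$ with linear coefficient
$\phi'(t)\ne0$.  By the inverse function theorem it has an
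inverse $s=\epsilon/\phi'(t)+\cdots$ which converges for small
$\epsilon$.  Define $g$ by $g(t)=t+s$. \qed \medskip

For $\xi\in W$ and $f,h\in K$ we have
\begin{equation} \label{bracket}
[f\xi,h\xi]=(f\xi(h)-h\xi(f))\xi.
\end{equation}
If $\xi\ne0$ then the kernel of $\xi$ is $F$, so the centralizer
of $\xi$ in $W$ is $F\xi$.  In particular $\xi^p\in F\xi$, which
justifies the definition of $c(\xi)$.  For $a\in F^{\times}$ and
$g\in\N$ we have
\begin{equation} \label{c}
(\ad\xi)^p=c(\xi)\ad\xi,\quad c(a\xi)=a^{p-1}c(\xi),\quad
c(g\cdot\xi)=g(c(\xi)).
\end{equation}

\begin{lemma} \label{forms}
Let $\xi\in W$ be nonzero. \medskip \\
(a) If $c(\xi)=0$ then $\xi=\partial_x$ for some
$x\in K\smallsetminus F$. \smallskip \\
(b) If $c(\xi)=1$ then $\xi=z\partial_z$ for some
$z\in K\smallsetminus F$. \smallskip \\
(c) If $\xi=(a_0+a_1x+a_2x^2)\partial_x$ with $a_j\in F$ then
$c(\xi)=(a_1^2-4a_0a_2)^{(p-1)/2}$.
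\end{lemma}

\proof (a) Since $\xi$ is nilpotent there is $z$ with
$\xi(z)\ne0$ and $\xi^2(z)=0$.  Take $x=z/\xi(z)$.

(b) The $F$-linear map $\xi$ is diagonalizable with eigenvalues
in $\F_p$, not all of them zero.  A suitable power $z$ of an
eigenvector satisfies $\xi(z)=z$.

(c) The restriction of $\ad\xi$ to $(F+Fx+Fx^2)\partial_x$ is
nonzero and has characteristic polynomial
$X^3-(a_1^2-4a_0a_2)X$.  Now use (\ref{c}). \qed

\begin{lemma} \label{sl2}
Let $L$ be separating, let $q>1$ be a power of $p$, and set
$E=L^q$.  Let $M\subset W(L)$ be a Lie algebra over $E$ with a
basis consisting of three $F$-linearly independent elements.
Then $M=(E+Ex+Ex^2)\partial_x$ for some
$x\in L\smallsetminus F$.
\end{lemma}

\proof Two $E$-independent elements of $M$ are $F$-independent,
so they do not commute.  Since every element of $\bigwedge^2M$
is decomposable, the bracket $\bigwedge^2M\ra M$ is injective,
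and hence onto.  Therefore $M$ is the Lie algebra of pure
elements in a quaternion algebra $Q$ over $E$
(cf.~\cite[I\,\S4]{Jac}).  The multiplication map
$L\otimes_EM\ra W(L)$ has a two-dimensional kernel.  This kernel
is a subalgebra, since
\begin{equation}
\sum_{j,l}a_jb_l[f_j\partial_t,f_l\partial_t]=
\Bigl(\sum_ja_jf_j\sum_lb_lf_l'-
\sum_ja_jf_j'\sum_lb_lf_l\Bigr)\partial_t.
\end{equation}
The pure elements of a quaternion division algebra contain no
two-dimensional subalgebra, so $L$ splits $Q$.  As $[L:E]=q$ is
odd, $Q$ is split over $E$.

Thus $M\cong\mathfrak{sl}_2(E)$ has a basis $e,h,f$ with
$[e,h]=e$, $[e,f]=2h$, and $[h,f]=f$.  Write $h=xe$ and $f=ze$
with $x,z\in L$.  By (\ref{bracket}) these relations give
$e(x)=1$, $e(z)=2x$, and $2x^2-z=z$.  Hence $e=\partial_x$ and
$z=x^2$. \qed \medskip

We have $g\cdot(f\partial_x)=g(f)\partial_{g(x)}$.  Hence $g$
stabilizes $F\partial_x$ if and only if $\partial_x(g(x))\in F$,
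that is, $g(x)\in F+Fx$.  Since $F\partial_x=[B(x),B(x)]$ we get
\begin{equation} \label{borel}
G(F\partial_x)=G(B(x))=\{g\in\N:g(x)\in F+Fx\}.
\end{equation}
If $M$ is $W(L)$ or $S(L,q,x)$ then the ratios of elements of
$M$ generate $L$, so $G(M)$ stabilizes $L$.  In particular,
$G(W(L))$ is the stabilizer of $L$.  Replacing $x$ by its image
under an element of $\mathrm{PGL}_2(K^q)$ transforms the basis
$\partial_x,x\partial_x,x^2\partial_x$ of $S(K,q,x)$ by the
adjoint action.  All automorphisms of $\mathfrak{sl}_2(K^q)$
arise in this way, and the basis determines $x$.  Therefore $g$
stabilizes $S(K,q,x)$ if and only if
$g(x)\in\mathrm{PGL}_2(K^q)\cdot x$.

We say that $M$ is {\em special} if it is one of $W(L)$,
$S(L,q,x)$, $B(x)$, or $F\xi$ with $c(\xi)\ne0$.  Then $M$ is a
Lie algebra over a local subfield $E_M\subset F$, namely $L^p$,
$L^q$, $F$, $F$ respectively, of dimension $p$, 3, 2, 1.  All
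members of $\M$ are special.

\begin{prop} \label{tangent}
Let $M$ be special.  There is a constant $C$ such that \medskip \\
(a) $\delta(g)\in M+W_{2i(g)-C}$ for every $g\ne1$ in $G(M)$.
\smallskip \\
(b) For every $\eta\ne0$ in $M$ there is $g\in G(M)$ with
$\delta(g)\equiv\eta\pmod{W_{2\ord\eta-C}}$.
\end{prop}

\proof Set $E=E_M$ and let $\eta_1,\dots,\eta_r$ be an $E$-basis
for $M$.

(a) We claim that $M$ is its own normalizer in $W$.  Suppose
$[\eta,M]\subset M$.  If $M=F\xi$ then $(\ad\xi)^2\eta=0$, so
$[\xi,\eta]=0$ by (\ref{c}), and hence $\eta\in M$.  In the
other cases $M=V\partial_x$ with $1,x\in V$.  Since
\begin{equation}
\eta=[\eta,x\partial_x]-x[\eta,\partial_x]
\end{equation}
we have $\eta\in(V+xV)\partial_x$.  This settles the case $V=L$.
If $M=B(x)$ we may assume $\eta=ax^2\partial_x$ with $a\in F$,
and then $[\eta,x\partial_x]=-ax^2\partial_x$ forces $a=0$.  If
$M=S(L,q,x)$ we may assume $\eta=ax^3\partial_x$ with $a\in E$.
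Then $[\eta,x^2\partial_x]=-ax^4\partial_x$ forces $a=0$,
because $x$ has degree $q\ge5$ over $E$.

By the claim, the $E$-linear map $W/M\ra(W/M)^r$ given by
$\eta\mapsto([\eta,\eta_j])_j$ is injective.  For $g\in G(M)$,
Lemma~\ref{calc}(e) gives
$[\delta(g),\eta_j]\in M+W_{2i(g)-C}$.  Statement (a) follows by
the equivalence of norms on $W/M$.

(b) If $\ord\eta\le C$ we may take $g=1$.  Hence, by
Lemma~\ref{calc}(b) and the equivalence of norms, it is enough
to treat $\eta=a\eta_j$ with $a\in E$ of large valuation.

Suppose $M=W(L)$, and write $L=k_L((y))$ with $k_L\subset k$.
Lemma~\ref{hensel} gives $g$ with $g(y)=y+\eta(y)$, and this $g$
stabilizes $L$.  If $M$ is $B(x)$ or $S(K,q,x)$ we use the basis
of elements $x^j\partial_x$, and apply Lemma~\ref{hensel} with
\begin{equation}
g(x)=x+a,\qquad g(x)=x+ax,\qquad g(x)=x/(1-ax)
\end{equation}
for $j=0,1,2$ respectively.  Suppose $M=S(L,q,x)$.  Restriction
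identifies $W(L)$ with the derivations of $L$.  The preceding
case, applied to $L$, gives an automorphism $g_0$ of $L$ which
stabilizes $M$ and satisfies
$v(g_0(y)-y-\eta(y))\ge2\ord\eta-C$.  Lemma~\ref{hensel} gives
$g\in\N$ with $g(y)=g_0(y)$.  Then $g$ extends $g_0$ and has the
required properties.

Finally, suppose $M=F\xi$ and $\eta=a\xi$.  Let $K'=K(\lambda)$
with $\lambda^{p-1}=c(\xi)$.  Then $K'/K$ is Galois with group
$\Delta$ of order dividing $p-1$, and
$\lambda=\lambda^p/c(\xi)$ lies in $F'=(K')^p$.  The derivation
$\xi$ extends uniquely to $K'$ and commutes with $\Delta$.  By
Lemma~\ref{forms}(b) we have $\xi=\lambda z\partial_z$ for some
$z\in K'$.  Let $\N'$ be the Nottingham group of $K'$, and let
$G'$ be the stabilizer of $F'\xi$ in $\N'$; this group is
normalized by $\Delta$.  Lemma~\ref{hensel} gives $g'\in\N'$
with $g'(z)=(1+a\lambda)z$.  Then $g'$ fixes $z\partial_z$, so
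$g'\in G'$.  By Lemma~\ref{calc}(a) we have
\begin{equation} \label{gprime}
g'=1+a\xi+O(n),\qquad n=2v'(a)-C,
\end{equation}
with respect to the normalized valuation $v'$ of $K'$.  The
conjugates of $g'$ under $\Delta$ also satisfy (\ref{gprime}).
Hence $\sigma\mapsto(g')^{-1}\sigma g'\sigma^{-1}$ is a cocycle
on $\Delta$ with values in the pro-$p$ group $P=G'\cap\N'_n$.
Since $p\nmid|\Delta|$ it is a coboundary, so some $g\in g'P$
commutes with $\Delta$.  This $g$ satisfies (\ref{gprime}), and
its restriction to $K$ is an element of $\N$ which stabilizes
$F'\xi\cap W=F\xi$. \qed \medskip

For a subgroup $H$ of $\N$ and a subgroup $M$ of $W$, let
$\gr_nH$ and $\gr_nM$ denote the images of $\delta(H\cap\N_n)$
and $M_n=M\cap W_n$ in $W_n/W_{n+1}$.  For $M$ special,
Proposition~\ref{tangent} gives
\begin{equation} \label{graded}
\gr_nG(M)=\gr_nM\quad\mbox{for all large }n.
\end{equation}
Let $\pi$ be a uniformizer of $E_M$.  Then $M_n/\pi M_n$ and
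$W_n/\pi W_n$ have dimensions $\dim_{E_M}M$ and $[K:E_M]$ over
the residue field of $E_M$.  Therefore
\begin{equation} \label{dim}
\hdim G(M)=\frac{\dim_{E_M}M}{[K:E_M]}.
\end{equation}

\section{Proof of Theorem \ref{structure}}

We attach a closed Lie subring $T(H)$ of $W$ to every closed
subgroup $H$ of $\N$.  When $H$ stabilizes no line we show in
turn that $T(H)$ is nonzero, that it is standard, and that $H$
is open in its stabilizer.

Fix an idempotent ultrafilter $\U$ on the positive integers, as
in the Galvin--Glazer proof of Hindman's theorem.  Thus $A\in\U$
if and only if $\{m:A-m\in\U\}\in\U$, where
$A-m=\{n\ge1:m+n\in A\}$.  Such ultrafilters exist by the
Ellis--Numakura lemma (see \cite{HS}).  We need two properties of
$\U$:
\begin{enumerate}
\item For each $d\ge1$ the set of multiples of $d$ lies in $\U$.
\item If $A\in\U$ then $A+A\in\U$.
\end{enumerate}
The first holds because the residue class modulo $d$ which lies
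in $\U$ is an idempotent of the group $\Z/d\Z$.  The second
holds because $(A+A)-m\supset A$ for $m\in A$.

Let $T(H)$ be the set of all limits
\begin{equation} \label{T}
\lim_{m\ra\U}t^{-m}\delta(g_m),
\end{equation}
where $(g_m)$ is a sequence in $H$ for which the limit exists.
For such a sequence $i(g_m)-m$ is bounded below on a set in
$\U$.  By property 1 we have $\lim_{\U}z^{m/d}=1$ for every unit
$z\in k[[t]]^{\times}$ and every $d\ge1$.  Hence if $E$ is a
local subfield with uniformizer $\pi$, we may replace $t^m$ in
(\ref{T}) by the element $\pi_m=\pi^{m/v(\pi)}$ of $E$.  It is
clear that $H\le H'$ implies $T(H)\subset T(H')$.

\begin{lemma} \label{lie}
(a) $T(H)$ is a closed Lie subring of $W$ which is stable under
$H$. \smallskip \\
(b) If $M$ is special and $H$ is an open subgroup of $G(M)$ then
$T(H)=M$.
\end{lemma}

\proof (a) An element lies in $T(H)$ if and only if its distance
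to $t^{-m}\delta(H)$ tends to 0 along $\U$.  Hence $T(H)$ is
closed.  It is closed under addition by Lemma~\ref{calc}(b), so
it is an $\F_p$-subspace.  It is stable under $\gamma\in H$ by
Lemma~\ref{calc}(d), since $(\gamma(t)/t)^m\ra1$.

Let $\xi,\eta\in T(H)\cap W_{-s}$ with $s\ge0$, and let $r\ge1$.
Let $A$ be the set of multiples $m\ge r+2s$ of $p$ such that
$t^m\xi$ and $t^m\eta$ lie in $\delta(H)+W_{m+r}$.  Then
$A\in\U$.  Given $m,m'\in A$, choose $g,h\in H$ with
$\delta(g)\in t^m\xi+W_{m+r}$ and
$\delta(h)\in t^{m'}\eta+W_{m'+r}$.  Since $t^m,t^{m'}\in F$,
Lemma~\ref{calc}(c) gives
\begin{equation}
\delta([g,h])\equiv t^{m+m'}[\xi,\eta]\pmod{W_{m+m'+r-s}}.
\end{equation}
As $A+A\in\U$ and $r$ is arbitrary, we get $[\xi,\eta]\in T(H)$.

(b) In (\ref{T}) we have $g_m\ra1$, so $T(H)=T(G(M))$.  Replace
$t^m$ by $\pi_m\in E_M$.  Then Proposition~\ref{tangent}(a)
gives $T(G(M))\subset M$, and Proposition~\ref{tangent}(b),
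applied to $\pi_m\eta$ for $\eta\in M$, gives the opposite
inclusion. \qed

\begin{lemma} \label{progression}
Suppose $H$ stabilizes no line.  Then there are $i_0,D\ge1$ such
that $H$ contains an element of depth $i_0+nD$ for every
$n\ge0$.
\end{lemma}

\proof A finite group $H$ stabilizes $F\partial_y$ for any
$y\in K^H\smallsetminus F$, so $H$ is infinite.  Let $\Cone$ be
the set of limits of convergent sequences $a_n\delta(g_n)$ with
$a_n\in F^{\times}$, $g_n\in H$, and $g_n\ra1$.  Since
$W_0\smallsetminus W_p$ is compact, $\Cone$ contains a nonzero
element.  By Lemma~\ref{calc}(c,d), $\Cone$ is closed under
brackets and stable under $H$.  Therefore it is not contained in
a line, so there are $\xi,\eta\in\Cone$ with $[\xi,\eta]\ne0$.

We may assume $c(\xi)\ne0$.  For otherwise $\xi=\partial_x$ and
$\eta=f(x)\partial_x$, where $f\in F[X]$ has degree $r$ with
$1\le r<p$.  Then
$\xi'=(\ad\xi)^{r-1}\eta=(a_0+a_1x)\partial_x$ with $a_1\ne0$,
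and by Lemma~\ref{forms}(c) we can replace $(\xi,\eta)$ by
$(\xi',\xi)$.

The integers $v(c(\xi))-(p-1)\ord\xi$ and
$\ord[\xi,\eta]-\ord\xi-\ord\eta$ are nonnegative, and are
unchanged if $\xi$ or $\eta$ is multiplied by an element of
$F^{\times}$.  Let $b$ be the larger of them and set $R=2b+1$.
After rescaling $\xi$ and $\eta$ we can find $g,h\in H$, of
finite depths at least $R$, such that
\begin{equation}
\delta(g)\equiv\xi\pmod{W_{i(g)+R}},\qquad
\delta(h)\equiv\eta\pmod{W_{i(h)+R}}.
\end{equation}
Set $i=i(g)$ and $D=v(c(\xi))$.  Then
$(p-1)i\le D\le(p-1)i+b$.

Let $w\in H$ have finite depth $j\ge R$, and define $w_0=w$ and
$w_{n+1}=[g,w_n]$.  By Lemma~\ref{calc}(c) and induction we have
\begin{equation} \label{iterate}
\delta(w_n)\equiv(\ad\xi)^n\delta(w)\pmod{W_{j+ni+R}}.
\end{equation}
Say that $w$ is good if $i(w_1)\le i+j+b$.  By (\ref{iterate}),
$h$ is good.  If $w$ is good then $[\xi,\delta(w)]$ has order
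$i(w_1)$, so $(\ad\xi)^p\delta(w)=c(\xi)[\xi,\delta(w)]$ has
order
\begin{equation}
i(w_1)+D\le j+pi+2b<j+pi+R.
\end{equation}
Hence $i(w_p)=i(w_1)+D$.  Since $i(w_{p-1})\ge i(w_1)+(p-2)i$,
it follows that $w_{p-1}$ is good as well.  By induction we get
$i(h_{1+n(p-1)})=i(h_1)+nD$ for all $n\ge0$. \qed \medskip

For $\xi_j=f_j\partial_t$ let $\Wr(\xi_1,\xi_2,\xi_3)\in K$
denote the Wronskian of $f_1,f_2,f_3$ with respect to
$\partial_t$.  It vanishes if and only if the $f_j$ are linearly
dependent over the field of constants $F$ \cite[Th.\,3.7]{Kap}.
The next formula is known from the theory of identities of
vector fields on the line (cf.~\cite{Raz}).

\begin{lemma} \label{wronski}
For $\xi_1,\xi_2,\xi_3,\eta\in W$ we have
\begin{equation}
\sum_{\sigma\in S_3}\sgn(\sigma)
[\xi_{\sigma(1)},[\xi_{\sigma(2)},[\xi_{\sigma(3)},\eta]]]
=-2\Wr(\xi_1,\xi_2,\xi_3)\,\eta.
\end{equation}
\end{lemma}

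\proof Write $\eta=h\partial_t$.  The coefficient of
$\partial_t$ in $[\xi_1,[\xi_2,[\xi_3,\eta]]]$ is a universal
integer combination of terms
$f_1^{(a)}f_2^{(b)}f_3^{(c)}h^{(d)}$ with $a+b+c+d=3$.  Only the
terms with $\{a,b,c\}=\{0,1,2\}$ survive alternation, so the
left side is a universal integer multiple of
$\Wr(\xi_1,\xi_2,\xi_3)\eta$.  For $(f_1,f_2,f_3,h)=(1,t,t^2,1)$
the left side is $-4\partial_t$ and the Wronskian is 2. \qed

\begin{prop} \label{standard}
If $H$ stabilizes no line then $T(H)$ is standard.
\end{prop}

\proof Set $M=T(H)$ and let $n\in\Z$.  By
Lemma~\ref{progression}, for every large multiple $m$ of $D$
there is $g_m\in H$ of depth $m+i_0+nD$.  The derivations of
order $i_0+nD$ form a compact set, so the limit (\ref{T}) exists
and has this order.  Thus the orders of the nonzero elements of
$M$ are unbounded above and below.

The $F$-span of $M$ is a nonzero $H$-stable subalgebra of $W$.
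It is not a line.  Nor does it have dimension 2, since then its
derived algebra would be an $H$-stable line.  Hence there are
$F$-independent elements $\xi_1,\xi_2,\xi_3\in M$.

Let $E=\{a\in K:aM\subset M\}$.  This is a closed $H$-stable
subring of $K$ which contains 1.  By Lemma~\ref{wronski} it
contains the Wronskian of any three elements of $M$.  Set
$w=\Wr(\xi_1,\xi_2,\xi_3)\ne0$, and for $\eta\in W$ let
$w_j(\eta)$ be the Wronskian obtained by replacing $\xi_j$ with
$\eta$.  Cramer's rule gives
\begin{equation} \label{cramer}
w\eta=w_1(\eta)\xi_1+w_2(\eta)\xi_2+w_3(\eta)\xi_3.
\end{equation}
Thus the $F$-linear map $(w_1,w_2,w_3):W\ra K^3$ is injective,
so $\min_jv(w_j(\eta))$ differs from $\ord\eta$ by a bounded
amount.  Letting $\eta$ vary in $M$ we find nonzero $z,z'\in E$
with $v(z)>0>v(z')$.

Since $E$ is closed it contains $\F_p[[z]]$.  The domain
$E[1/z]$ is finite over $\F_p((z))$, so it is a local subfield
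of $K$.  The ring $E$ contains an $\F_p[[z]]$-lattice $\Lambda$
in this field, and hence it contains
$\bigcup_{n\ge0}(z')^n\Lambda=E[1/z]$.  Therefore $E$ is a local
subfield, and by (\ref{cramer}) we have
$M=E\xi_1+E\xi_2+E\xi_3$.

Write $E=L^q$ with $L$ separating.  Then $H$ stabilizes $L$, so
by Lemma~\ref{lie}(b) we get $M\subset T(G(W(L)))=W(L)$.  If
$q=1$ then $M$ is a nonzero $L$-subspace of $W(L)$, so
$M=W(L)$.  If $q>1$ then $M=(E+Ex+Ex^2)\partial_x$ by
Lemma~\ref{sl2}.  This is $W(L)$ if $q=3$, and $S(L,q,x)$ if
$q\ge5$. \qed

\begin{prop} \label{open}
If $M=T(H)$ is standard then $H$ is an open subgroup of $G(M)$.
\end{prop}

\proof By Lemma~\ref{lie}(a) we have $H\le G(M)$.  Let $J$ be
the set of $n\ge1$ such that $\gr_nH=\gr_nM$.  By (\ref{graded})
it suffices to show that $J$ contains all large integers.  In
this proof $[a,b]$, for $a,b\in\Z$, denotes an interval of
integers.

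Let $R\ge1$, and choose representatives for the finite group
$M_0/M_{R+1}$.  For all $m$ in some set in $\U$, each
representative $\eta$ satisfies
$\pi_m\eta\in\delta(H)+W_{m+R+1}$, where $\pi_m\in E_M$.  Since
$\pi_mM_0=M_m$, this and (\ref{graded}) show that
$[m,m+R]\subset J$ for arbitrarily large $m$.

A standard Lie ring satisfies $[M,M]=M$, as one sees by applying
(\ref{bracket}) to the basis elements $x^j\partial_x$.  Hence
for $a,b\in\Z$ the additive group $[M_a,M_b]$ generated by
brackets is a lattice in the $E_M$-vector space $M$.  Up to
multiplication by elements of $E_M^{\times}$ there are only
finitely many lattices $M_a$.  Therefore there is $s\ge0$ such
that
\begin{equation} \label{perfect}
M_{a+b+s}\subset[M_a,M_b]\quad\mbox{for all }a,b\in\Z.
\end{equation}

We claim that if $a,b$ are sufficiently large, and $J$ contains
$[a,a+s]$ and $[b,b+s]$, then $a+b+s\in J$.  Indeed, $\delta$
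induces a homomorphism $H\cap\N_a\ra W_a/W_{a+s+1}$.  By
Proposition~\ref{tangent}(a) its image is contained in the image
of $M_a$.  The two images have the same order because
$[a,a+s]\subset J$, so they are equal.  The same holds for $b$.
Hence by Lemma~\ref{calc}(b,c) every element of $[M_a,M_b]$ lies
in $\delta(H)+W_{a+b+s+1}$.  The claim now follows from
(\ref{perfect}).

Take $R>2s$ and a sufficiently large $m$ with
$[m,m+R]\subset J$.  By the claim, if $[b,b']\subset J$ with
$b\ge m$ and $b'-b\ge s$, then $[b+m+s,\,b'+m+R-s]\subset J$.  By
induction $J$ contains
\begin{equation}
[m+n(m+s),\;m+R+n(m+R-s)]
\end{equation}
for every $n\ge0$.  The left endpoints of these intervals are
equally spaced, and their lengths $R+n(R-2s)$ tend to infinity.
Hence they cover all large integers. \qed \medskip

Propositions~\ref{standard} and \ref{open} show that a closed
subgroup which stabilizes no line is open in $G(M)$ for some
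standard $M$.  Conversely, let $H$ be an open subgroup of $G(M)$
with $M$ standard.  Then $M=T(H)$ by Lemma~\ref{lie}(b), which
proves uniqueness.  If $H$ stabilized a line then by
Lemma~\ref{forms}(a) and (\ref{borel}) we would have
$H\le G(M')$ with $M'$ special of the form $F\xi$ or $B(x)$.
This would give $M\subset M'$, which is impossible because $M$
contains three $F$-independent elements.  This completes the
proof of Theorem~\ref{structure}.

\section{Proof of Theorem \ref{main}}

We show that every closed subgroup of infinite index stabilizes
a member of $\M$, and that no member of $\M$ contains another.
A group which stabilizes $L$ may permute the fields between $L$
and $K$ nontrivially, so the first step requires a lemma.

\begin{lemma} \label{primitive}
If $H\le\N$ stabilizes a separating subfield $L\ne K$, then $H$
stabilizes a primitive subfield.
\end{lemma}

\proof If $kL=K$ then every field between $L$ and $K$ has the
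form $k_1L$ with $k_1\subset k$, and hence is stable under $H$.
Otherwise we may replace $L$ by $kL$, so that $K/L$ is totally
ramified and $K=L(t)$.  For $L\subset L_1\subset K$ let
$\Sigma(L_1)$ be the set of $L_1$-embeddings of $K$ in
$K^{sep}$.  Let $j$ be the largest value of
$v(\sigma(t)-\tau(t))$ for distinct $\sigma,\tau\in\Sigma(L)$.
The condition $v(\sigma(t)-\tau(t))\ge j$ defines an equivalence
relation on $\Sigma(L)$ which is invariant under the transitive
action of $\Gal(K^{sep}/L)$.  Hence the class of the inclusion
map is $\Sigma(L')$ for some intermediate field $L'\ne K$.  It
suffices to show that $H$ stabilizes every field $L_1$ between
$L'$ and $K$.

Let $g\in H$.  Extend $g$ to the maximal tamely ramified
extension $K^{tame}$ of $K$ by letting it fix the algebraic
closure of $k$, and multiply $t^{1/n}$ by the principal unit
$(g(t)/t)^{1/n}$ for $p\nmid n$.  Let $\bar g$ be a further
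extension to $K^{sep}$.  Every nonzero $z\in K^{sep}$ has a
$p$-power which is the product of a principal unit and an
element of $K^{tame}$.  Hence $\bar g(z)/z$ is a principal unit.

For $\sigma\in\Sigma(L')$ set
$\tau=\bar g\sigma g^{-1}\in\Sigma(L)$.  Then
\begin{equation}
\tau(g(t))-g(t)=\bar g(\sigma(t)-t).
\end{equation}
Since $g(t)\in t+t^2k[[t]]$ and $\tau$ is continuous and
$k$-linear, the left side is the product of $\tau(t)-t$ and a
principal unit.  The right side is the product of $\sigma(t)-t$
and a principal unit.  As $v(\sigma(t)-t)\ge j$ we get
$v(\sigma(t)-\tau(t))>j$, so $\tau=\sigma$.  Thus
$\Sigma(g(L_1))=\bar g\Sigma(L_1)g^{-1}=\Sigma(L_1)$, and
$g(L_1)=L_1$. \qed \medskip

Let $H$ be a closed subgroup of infinite index in $\N$.  Suppose
first that $H$ stabilizes no line.  By Theorem~\ref{structure},
$H$ is open in $G(M)$, where $M$ is $W(L)$ or $S(L,q,x)$.  If
$L\ne K$ then $H$ stabilizes a member of $\M$ of type 1, by
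Lemma~\ref{primitive}.  If $L=K$ then $M=S(K,q,x)$, because
$G(W)=\N$.  Here $q\ge q_0$, and $H$ stabilizes the
$K^{q_0}$-span $S(K,q_0,x)$ of $M$.

Now suppose that $H$ stabilizes a line $F\xi$.  If this line is
not of type 3 then $c(\xi)=\theta^{\nu}$ for some $\theta\in F$.
If $\theta=0$ then $\xi=\partial_x$, and $g(x)\in F+Fx$ for all
$g\in H$ by (\ref{borel}).  Hence $H$ stabilizes $B(x)$, and
also $S(K,p,x)$ if $p\ge5$.  Assume then that $\theta\ne0$.  For
$g\in H$ write $g\cdot\xi=a_g\xi$.  By Lemma~\ref{calc}(e),
$a_g$ is a principal unit of $F$, and by (\ref{c}) we have
\begin{equation} \label{ag}
g(c(\xi))=a_g^{p-1}c(\xi).
\end{equation}

If $p=3$ we may rescale $\xi$ so that $c(\xi)=1$, and hence
$\xi=z\partial_z$.  Then $a_g=1$ by (\ref{ag}), so $g$
stabilizes the eigenspace $Fz$ of $\xi$.  Therefore $H$
stabilizes $B(z)$.

If $p\ge5$, let $M\subset W$ be the kernel of
$(\ad\xi)^3-\theta\ad\xi$.  By (\ref{ag}) the principal unit
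$g(\theta)/(a_g^2\theta)$ is a $\nu$th root of unity.  Hence
$g(\theta)=a_g^2\theta$, so $H$ stabilizes $M$.  Over
$K'=K(\sqrt{\theta})$ we have $\xi=\sqrt{\theta}\,z\partial_z$
by Lemma~\ref{forms}(b), and $\ad\xi$ multiplies
$z^j\partial_z$ by $(j-1)\sqrt{\theta}$ for $0\le j<p$.
Therefore $F(\sqrt{\theta})\otimes_FM$ is spanned by
$\partial_z$, $z\partial_z$, $z^2\partial_z$.  It follows that
$M$ is a three-dimensional $F$-subalgebra of $W$, so
$M=S(K,p,x)$ for some $x$ by Lemma~\ref{sl2}.  Thus in all cases
$H$ stabilizes a member of $\M$.

Next let $M\subset M'$ be members of $\M$; we show that $M=M'$.
The members of types 2, 3, 4 are proper $K^{q_0}$-subspaces of
$W$.  Since $K^{q_0}L=K$ for separating $L$, none of them
contains a ring $W(L)$.  If $M'=W(L)$ then the ratios of
elements of $M$ lie in $L$.  Since $K^{q_0}\not\subset L$, this
forces $M=W(L_1)$ with $L_1\subset L$, and then $L_1=L$ because
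$L_1$ is primitive.  So we may assume that neither ring has type
1.  If they have the same type then they have the same dimension
over $K^{q_0}$, and are equal.  If they have different types
then, by comparing the dimensions of their $F$-spans, we are
left with two possibilities:
\begin{enumerate}
\item $M=F\xi$, and $M'$ has type 2 with $p\ge5$ or type 4 with
$p=3$.  Then $c(\xi)$ is a $\nu$th power by
Lemma~\ref{forms}(c), a contradiction.
\item $p=3$, $M$ has type 3 or 4, and $M'$ has type 2.  Then
$\dim_{K^9}M\ge3=\dim_{K^9}M'$, so $M=M'$.  This is impossible
because their $F$-spans differ.
\end{enumerate}

For $M\in\M$, Lemma~\ref{lie}(b) gives $T(G(M))=M\ne W$, while
$T(H)=W$ for every open subgroup $H$ of $\N=G(W)$.  Hence $G(M)$
has infinite index, and $M\mapsto G(M)$ is one-to-one.  If
$G(M)\le H$ with $H$ closed of infinite index, then $H\le G(M')$
for some $M'\in\M$.  Applying $T$ we get $M\subset M'$, so
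$M=M'$ and $H=G(M)$.  Thus $G(M)$ is weakly maximal.
Conversely, a weakly maximal subgroup is contained in some
$G(M)$, and is therefore equal to it.  This proves
Theorem~\ref{main}. \medskip

\noindent
{\em Proof of Corollary \ref{count}:}
The dimensions are given by (\ref{dim}).  By the same formula
and (\ref{borel}), the stabilizer of a line has dimension at
most $2/p$.  The primitive subfields $k((t^{\ell}))$, for primes
$\ell\ne p$, give weakly maximal subgroups with distinct
dimensions, and hence infinitely many conjugacy classes.  Each
$G(M)$ has only countably many open subgroups, so it remains to
show that the special Lie rings fall into countably many
$\N$-orbits.

By Lemma~\ref{hensel} the orbits of $\N$ on $K\smallsetminus F$
are open, so there are countably many of them.  This takes care
of the rings $B(x)$ and the fields $L=k_L((y))$.  For fixed $L$,
Lemma~\ref{hensel} shows that the automorphisms of $L$ which are
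close to the identity extend to elements of $\N$.  By the same
lemma applied to $L$, the orbits of $G(W(L))$ on
$L\smallsetminus F$ are open in $L$.  This takes care of the
rings $S(L,q,x)$.

Finally, suppose $c(\xi)\ne0$.  By (\ref{c}) we have
$W=F\xi\oplus[W,\xi]$, so every $\epsilon\in W_n$ can be written
as $a\xi+[\eta,\xi]$ with $a\in F$, $v(a)\ge n-C$, and
$\eta\in W_{n-C}$.  For $n$ large let $g\in\N$ satisfy
$\delta(g)=-\eta$.  Lemma~\ref{calc}(e) gives
\begin{equation}
(1-a)\bigl(g\cdot(\xi+\epsilon)\bigr)\equiv\xi\pmod{W_{2n-C}}.
\end{equation}
By iterating and passing to the limit we get an element of $\N$
which carries $F(\xi+\epsilon)$ to $F\xi$.  Hence the orbit of
$F\xi$ is open in the projective space of lines, and there are
only countably many such orbits. \qed

\end{document}
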